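\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{assumption}{Assumption}
\newtheorem{remark}{Remark}
\def\EE{{\mathbb E}}
\def\PP{{\mathbb P}}
\def\RR{{\mathbb R}}
\def\calF{{\mathcal F}}
\def\eps{\varepsilon}
\def\kb{\bar\kappa}
\def\Reg{\textsf{Regret}}

\begin{document}
\title{SGD with Dependent Data:\\ Better Regret Requires Nearly Quadratic Memory}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Stochastic gradient descent (SGD) stores $d$ numbers, whereas least squares stores $d^2$. We determine what this saving costs in regret when the covariates are dependent or non-stationary. Without an eigenvalue condition, SGD has regret $O(\sqrt T)$ in online linear regression and $O(T^{3/4})$ in the two-armed linear contextual bandit. Least squares attains $O(d\log T)$ and $O(\sqrt{dT\log T})$.

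We prove that the rates of SGD are optimal, up to constants, among all randomized algorithms with $d^{2-\delta}$ bits of memory, for every $\delta\in(0,1)$ and every polynomial horizon $T\ge d^2$. The same holds for the Perceptron's mistake bound $1/\gamma^2$. The regret exponents persist, up to an arbitrarily small loss, for memory $d^2/\mathrm{polylog}(T)$ and for horizons as long as $\exp(d^{c})$. When the conditional covariances have condition number $\kappa$, the lower bounds become $\min\{\sqrt T,d\sqrt\kappa\}$ and $\min\{T^{3/4},\kappa^{1/4}\sqrt{dT}\}$. The proofs rest on an entropy inequality with a sharp leading term, which we iterate along a tree of nested random subspaces.
\end{abstract}

\section{Introduction}

The appeal of SGD in online learning and decision making is that it keeps a single vector. Shen, Zhang and Zhou (2026) showed that this economy is compatible with dependent data. For martingale-type covariates, which need be neither stationary nor mixing, they obtained the optimal order in $T$ for estimation and for bandit regret. Their theory requires every conditional covariance to be bounded below, and their bounds grow polynomially with its condition number. Recursive least squares needs no such condition. It has regret $O(d\log T)$ in regression (Vovk, 2001; Azoury and Warmuth, 2001) and leads to regret $O(\sqrt{dT\log T})$ in two-armed bandits (Foster and Rakhlin, 2020). It does, however, store a $d\times d$ matrix.

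For regression with i.i.d.\ data the matrix is unnecessary: averaged SGD has regret $O(d\log T)$ whatever the covariance (Bach and Moulines, 2013). For general dependent data, the standard linear-memory guarantees date from the 1990s. They are $O(\sqrt T)$ for regression (Cesa-Bianchi, Long and Warmuth, 1996) and $O(T^{3/4})$ for bandits (Abe and Long, 1999). The classical matching lower bounds use about $\sqrt T$ orthogonal directions, so they stop at $T\approx d^2$. This leaves open whether momentum, sketching, or some other small-memory device can exploit the finite dimension once $T\gg d^2$.

We show that none can. The table gives the optimal worst-case rates when $T\ge d^2$ and $\gamma^{-2}\geq d$ are polynomial in $d$. The lower bounds in the last column are the subject of this paper.

\begin{center}
\begin{tabular}{lcc}
\hline
 & $\widetilde O(d^2)$ bits & from $\widetilde O(d)$ to $d^{2-\delta}$ bits\\
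\hline
Regression regret & $\widetilde\Theta(d)$ & $\Theta(\sqrt T)$\\
Mistakes at margin $\gamma$ & $\widetilde\Theta(d)$ & $\Theta(\gamma^{-2})$\\
Two-armed bandit regret & $\widetilde\Theta(\sqrt{dT})$ & $\Theta(T^{3/4})$\\
\hline
\end{tabular}
\end{center}

The contributions are as follows.
\begin{enumerate}
\item {\it Linear Regression:} Theorem~\ref{thm:reg} shows that SGD has optimal regret among all algorithms with $d^{2-\delta}$ bits. It places no restriction on the form of the updates or on running time. It also rules out confidence intervals of root-$T$ length for the conditional means.

\item {\it Linear Classification:} Theorem~\ref{thm:class} shows that the Perceptron is optimal in the same sense, even on a sequence fixed in advance.

\item {\it Contextual Bandit:} Theorem~\ref{thm:bandit} shows that the optimal regret exponent is $3/4$ rather than $1/2$. An eigenvalue condition like that of Shen, Zhang and Zhou (2026) therefore cannot simply be dropped. When it is imposed, a polynomial dependence on the condition number remains necessary.

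\item {\it A Forgetting Inequality:} Suppose a learner sees all but $b$ of $n$ random coordinates of a vector and then compresses what it saw. Lemma~\ref{lem:forget} shows that its uncertainty spreads over all $n$ dimensions, with essentially no loss of total variance. The lemma applies to an arbitrary prior, so it can be iterated.
\end{enumerate}
Earlier work, and the ideas borrowed from it, are discussed in Section~\ref{sec:lit}.

\paragraph*{Notation} We write $\|\cdot\|$ for the Euclidean norm, $P_S$ for the orthogonal projection onto $S$, and $P_S^\perp=I-P_S$. A \emph{uniform} subspace, basis or nested sequence of subspaces has the rotation-invariant law. Mutual information is $I(\cdot\,;\cdot)$ and differential entropy is $h(\cdot)$, both in nats. The entropy of a vector that lies in a known subspace is taken with respect to Lebesgue measure on that subspace. The letters $c,C$ and the constants in $O(\cdot)$ are absolute. A tilde hides logarithmic factors.

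\section{Linear Regression with Dependent Data}\label{sec:LR}

\subsection{Preliminaries: Data and Memory}

At times $t=1,\ldots,T$ the learner sees $X_t\in\RR^d$, predicts $\widehat Y_t$, and then sees
$$Y_t=X_t^\top\beta^*+\xi_t,\qquad \|\beta^*\|\le1 .$$
Its regret is $\Reg(T)=\EE\sum_{t\le T}(\widehat Y_t-X_t^\top\beta^*)^2$. Let $\calF_t$ be the history before time $t$, and let $\calF_t^+$ also include $X_t$ and the learner's output. We assume $d\ge3$ and $T\ge d^2$ throughout.

\begin{assumption}[Covariates]\label{as:cov}
For a parameter $\kappa\in[1,\infty]$ and every unit vector $w$, almost surely,
$$\|X_t\|\le1,\quad \EE\{X_t|\calF_t\}=0,\quad \EE\{e^{d(w^\top X_t)^2/C_0}|\calF_t\}\le2,\quad \EE\{X_tX_t^\top|\calF_t\}\succeq \frac{I}{4\kappa d},$$
where $C_0$ is a sufficiently large absolute constant.
\end{assumption}

\begin{assumption}[Noise]\label{as:noise}
Almost surely, $\EE\{\xi_t|\calF_t^+\}=0$ and $\EE\{\xi_t^2|\calF_t^+\}\le1$.
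\end{assumption}

Assumption~\ref{as:cov} is the covariate condition of Shen, Zhang and Zhou (2026), for covariates scaled to the unit ball and with $\lambda_{\max}/\lambda_{\min}=O(\kappa)$. The value $\kappa=\infty$ means that there is no eigenvalue condition. We set
$$\kb=\min\{\kappa,\;T/d^2\}.$$

\begin{definition}[$M$-bit Algorithm]
An $M$-bit algorithm carries a state in $\{0,1\}^M$ from one round to the next. Its output and its next state are arbitrary measurable functions of the current state, the data revealed so far in the current round, the time $t$, and a random seed. Neither the time nor the seed counts as memory.
\end{definition}

\subsection{Optimal Regret below Quadratic Memory}

Projected SGD starts from $\beta_1=0$, predicts $X_t^\top\beta_t$, and updates
\begin{equation}\label{eq:sgd}
\beta_{t+1}=\Pi\big(\beta_t-\eta(X_t^\top\beta_t-Y_t)X_t\big),
\end{equation}
where $\Pi$ is the projection onto the unit ball. Part (1) below is classical.

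\begin{proposition}[Linear Memory]\label{prop:upper}
Under Assumptions~\ref{as:cov} and \ref{as:noise}, the following can be achieved with $O(d\log T)$ bits.
\begin{enumerate}
\item[(1)] With $\eta=T^{-1/2}$, the update \eqref{eq:sgd} has $\Reg(T)\le C\sqrt T$.
\item[(2)] If Assumption~\ref{as:noise} also holds conditionally on the whole covariate sequence, a restarted version has $\Reg(T)\le Cd\sqrt\kappa\,(\log T)^{3/2}$.
\end{enumerate}
\end{proposition}

Our main result is the converse. The integer $r$ is the depth of a recursion and may be chosen freely.

\begin{theorem}[Regression Lower Bound]\label{thm:reg}
Let $r\ge1$ be an integer such that
\begin{equation}\label{eq:mem}
\kb^{1/(2r)}\,r^6\,(M+d\log d)\log d\le c\,d^2 .
\end{equation}
For every $M$-bit algorithm there is an instance satisfying Assumptions~\ref{as:cov} and \ref{as:noise} on which
$$\Reg(T)\ge (Cr)^{-r}\min\{\sqrt T,\;d\sqrt\kappa\}.$$
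The observations of this instance are independent, with time-varying laws fixed in advance. One may take either $\xi_t\sim N(0,1)$ or $Y_t\in\{-1,1\}$.
\end{theorem}

\begin{corollary}[Two Memory Regimes]\label{cor:regimes}
Fix $\delta,\zeta\in(0,1)$ and $A\ge2$, and let $d$ be sufficiently large.
\begin{enumerate}
\item[(1)] If $M\le d^{2-\delta}$ and $T\le d^A$, then \eqref{eq:mem} holds for some $r$ depending only on $A$ and $\delta$.
\item[(2)] If $(M+d)(\log T)^{9+1/\zeta}\le d^2$, then \eqref{eq:mem} holds for some $r$ with $(Cr)^r\le T^\zeta$.
\end{enumerate}
For $\kappa=\infty$, the worst-case regret is therefore at least $c_{A,\delta}\sqrt T$ in case (1) and at least $T^{1/2-\zeta}$ in case (2).
\end{corollary}

Proposition~\ref{prop:upper}(2) applies to the hard instance, so the dependence on $\kappa$ is also sharp, up to logarithms, when the covariates do not react to the noise.

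\begin{remark}[Exp-concave Optimization]
With labels in $\{-1,1\}$, the squared loss is Lipschitz and exp-concave on the unit ball. The expected regret against the best parameter in hindsight is at least $\Reg(T)$. Hence no method with $d^{2-\delta}$ bits can have regret $\mathrm{poly}(d)\,T^{1/2-\zeta}$ in online exp-concave optimization. In particular, the quadratic storage of the online Newton step (Hazan, Agarwal and Kale, 2007) is essentially necessary.
\end{remark}

\begin{corollary}[Inference]\label{cor:inf}
Assume \eqref{eq:mem}. Suppose an $M$-bit algorithm outputs intervals $J_t$ in place of predictions, with $\PP(X_t^\top\beta^*\in J_t)\ge0.9$ for all $t$ and all instances. On some instance, their average expected length is at least $(Cr)^{-r}\min\{T^{-1/4},\kappa^{1/4}\sqrt{d/T}\}$.
\end{corollary}

\subsection{A Forgetting Inequality}

We measure uncertainty by the entropy that survives after most coordinates of a vector have been revealed.

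\begin{definition}[Residual Entropy]
Let $x\in\RR^n$ be a bounded random vector and $Z$ any side information. Let $U$ be a uniform $u$-dimensional subspace, independent of $(x,Z)$. Set
$$H_u(x|Z)=\frac1u\,h\big(P_Ux\,\big|\,P_U^\perp x,\,U,\,Z\big).$$
\end{definition}

This definition and the next two lemmas apply equally when $\RR^n$ is replaced by an $n$-dimensional subspace determined by $Z$.

\begin{lemma}\label{lem:mono}
Let $e=(e_1,\ldots,e_n)$ be a uniform orthonormal basis independent of $(x,Z)$, and put $h_i=h(e_i^\top x\,|\,e_1^\top x,\ldots,e_{i-1}^\top x,e,Z)$. Then $h_1\ge\cdots\ge h_n$. Consequently, $h_i\ge H_u(x|Z)$ for $i\le n-u$, and $h_1\ge h(x|Z)/n\ge H_u(x|Z)$.
\end{lemma}
\begin{proof}
Removing $e_1^\top x$ from the conditioning in $h_{i+1}$ cannot decrease it, and by exchangeability the result is $h_i$. By the chain rule, $h(x|Z)/n$ is the average of all the $h_i$, and $H_u(x|Z)$ is the average of the last $u$.
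\end{proof}

\begin{lemma}[Forgetting Inequality]\label{lem:forget}
Let $k,b,u,n$ be positive integers with $2k\le b\le u\le n/2$. Let $x\in\RR^n$ satisfy $\|x\|\le1$, and let $B$ be a uniform $b$-dimensional subspace independent of $(x,Z)$. Let $s$ take at most $e^{M'}$ values and be conditionally independent of $x$ given $(B,P_B^\perp x,Z)$. Then, for any finite $\ell\ge\max\{\log n,-H_b(x|Z)\}$,
$$H_u(x|Z,s)\ \ge\ H_b(x|Z)+\frac12\log\frac bn-\frac{Ck\ell}{b}-\frac{M'}{ku}.$$
\end{lemma}

The term $\frac12\log(b/n)$ has a simple meaning. Variance $v$ in each of $b$ directions becomes variance $vb/n$ in each of $n$ directions once $B$ is forgotten. This is what happens to a learner that stores only the vector $P_B^\perp x$. The lemma says that a message much shorter than $bu/\ell$ does essentially no better.

\subsection{A Tree of Nested Subspaces}\label{sec:tree}

Suppose the covariates come from a subspace $S_{j-1}$ and then from a slightly larger subspace $S_j$. Only the few directions in $S_j\cap S_{j-1}^\perp$ are new, and least squares pays only for those. A learner with small memory cannot tell which directions are new, so it faces a fresh problem in all of $S_j$. With $L$ enlargements, one problem becomes $L$ problems of comparable dimension, each with about $1/L$ of the squared signal. After $r$ levels there are $L^r$ problems. Each takes about $d^2L^r$ rounds to learn and costs regret about $d$. Thus $T\approx d^2L^{2r}$, and the regret is about $dL^r\approx\sqrt T$.

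\medskip\noindent\textbf{Construction.} Fix $\eps=10^{-3}$ and integers $L,r\ge1$, and put
$$u=\lfloor d/(4r)\rfloor,\qquad b=\lfloor u/L\rfloor .$$
Let $\beta$ be uniform on the unit ball of $\RR^d$, and let $\Xi$ be side information about $\beta$. Each node of an $L$-ary tree of depth $r$ receives a subspace $S$ and an \emph{offset} $m\in\RR^d$. The root has $S=\RR^d$ and $m=0$. At an internal node, draw a uniform nested sequence
$$S_0\subset S_1\subset\cdots\subset S_L\subset S,\qquad \dim S_j=\dim S-u-(L-j)b,$$
using fresh randomness independent of $(\beta,\Xi)$. Child $j\in\{1,\ldots,L\}$ receives the subspace $S_j$. Its offset is $m+P_{S_{j-1}}(\beta-m)$, rounded to a fixed grid with Euclidean error at most $d^{-2r-2}$.

All these subspaces have dimension at least $d-2ur\ge d/2$. Apart from rounding, $\|\beta-m\|$ does not increase down the tree. Hence $\|m\|\le3$, and an offset takes at most $\exp(Cdr\log d)$ values.

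\medskip\noindent\textbf{Traversal.} The leaves are visited from left to right by a process with an $M$-bit state. At a leaf with subspace $S$ and offset $m$, the next state is any function of the current state, of $(S,m,P_S\beta,\Xi)$, and of fresh randomness. This covers every $M$-bit algorithm that receives any number of observations with covariates in $S$.

\begin{proposition}[Every Leaf Is a New Problem]\label{prop:tree}
Suppose $I(\beta;\Xi)\le\eps u/2$ and
\begin{equation}\label{eq:treecond}
L\,r^6\,(M+d\log d)\log d\le c_0d^2
\end{equation}
for a sufficiently small absolute constant $c_0$. Fix a leaf, with subspace $S$ of dimension $n$ and offset $m$. Let $\sigma$ be the state on arrival, $Z=(S,m,\sigma,\Xi)$, and $\theta=P_S(\beta-m)$. There is a deterministic number $v$ with
$$\frac{(16rL)^{-r}}{2d}\le v\le\frac{L^{-r}}{d},\qquad \frac{h(\theta|Z)}{n}\ge\frac12\log(2\pi ev)-2\eps,\qquad \frac{\EE\|\theta\|^2}{n}\le(1+\eps)v .$$
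\end{proposition}

Thus $\theta$ has almost the largest entropy that its second moment allows. It follows that even the sign of $X^\top\theta$ is hard to predict.

\begin{lemma}\label{lem:sign}
In the setting of Proposition~\ref{prop:tree}, let $O$ be further information with $I(\theta;O|Z)\le\eps n$. Given $(\beta,Z,O)$, let $X$ be uniform on the unit sphere of $S$. Every guess $a=a(Z,O,X)\in\{-1,1\}$ satisfies
$$\PP\big(a\,X^\top\theta\le-\sqrt v/2\big)\ge1/4 .$$
\end{lemma}

\section{Linear Classification with Dependent Data}\label{sec:class}

The phenomenon does not depend on noise. In online classification, the learner sees $z_t$ with $\|z_t\|\le1$, predicts its label, and then sees the label $y_t\in\{-1,1\}$. The sequence has margin $\gamma$ if $y_tw^\top z_t\ge\gamma$ for all $t$, for some $w$ with $\|w\|\le1$. The Perceptron makes at most $\gamma^{-2}$ mistakes (Novikoff, 1962). Cutting-plane methods store a matrix and make $O(d\log(d/\gamma))$ mistakes (Vaidya, 1996).

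\begin{theorem}[Optimality of the Perceptron]\label{thm:class}
Let $0<\gamma\le d^{-1/2}$, and let $r\ge1$ be an integer with
$$(\gamma^2d)^{-1/r}\,r^6\,(M+d\log d)\log d\le c\,d^2 .$$
For every $M$-bit algorithm there is a fixed sequence with margin $\gamma$ on which the expected number of mistakes is at least $(Cr)^{-r}\gamma^{-2}$.
\end{theorem}

For $M\le d^{2-\delta}$ and $\gamma\ge d^{-A}$ one can take $r$ constant, and the bound is $\Omega(\gamma^{-2})$.

\section{Contextual Linear Bandit with Dependent Data}\label{sec:bandit}

There are two arms, with parameters $\beta_1^*,\beta_2^*$ in the unit ball. The learner sees $X_t$, pulls an arm $a_t$, and receives $Y_t=X_t^\top\beta_{a_t}^*+\xi_t$. In this section,
$$\Reg(T)=\EE\sum_{t\le T}\Big(\max_iX_t^\top\beta_i^*-X_t^\top\beta_{a_t}^*\Big).$$

\subsection{Optimal Regret}

The upper bound uses the exploration rule of Abe and Long (1999), in the form given by Foster and Rakhlin (2020).

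\medskip\noindent\textbf{Algorithm.} Keep one iterate for each arm. Let $g_t\ge0$ be the gap between the two predicted rewards. Pull the arm with the smaller prediction with probability $\pi_t=1/(2+T^{1/4}g_t)$, and otherwise pull the other arm. Update the pulled arm by \eqref{eq:sgd} with $\eta=T^{-1/2}$.

\begin{proposition}\label{prop:banditupper}
Under Assumptions~\ref{as:cov} and \ref{as:noise}, this algorithm has $\Reg(T)\le CT^{3/4}$ and needs $O(d\log T)$ bits.
\end{proposition}

\begin{theorem}[Bandit Lower Bound]\label{thm:bandit}
Assume \eqref{eq:mem}. For every $M$-bit algorithm there is an instance satisfying Assumption~\ref{as:cov}, with independent covariates and $N(0,1)$ noise, on which
$$\Reg(T)\ge(Cr)^{-r}\min\{T^{3/4},\;\kappa^{1/4}\sqrt{dT}\}.$$
This holds even if the rewards of both arms are revealed after every round.
\end{theorem}

For $\kappa=\infty$, the two regimes of Corollary~\ref{cor:regimes} give the lower bounds $c_{A,\delta}T^{3/4}$ and $T^{3/4-\zeta}$.

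\begin{remark}[Arm Optimality]\label{rem:arm}
The hard instance also satisfies the arm-optimality condition of Shen, Zhang and Zhou (2026). For each arm, the second-moment matrix of $X_t$, restricted to the cone where that arm wins by $c\|X_t\|/\sqrt d$, is at least $cI/(\kappa d)$. For finite $\kappa$, we do not claim that the power $\kappa^{1/4}$ is attainable.
\end{remark}

\subsection{Related Literature}\label{sec:lit}

Two approaches have been used to avoid storing a matrix. One imposes eigenvalue conditions and runs SGD (Ding, Hsieh and Sharpnack, 2021; Shen, Zhang and Zhou, 2026). The other sketches the matrix, which is effective when its spectrum decays quickly (Luo et al., 2016; Kuzborskij, Cella and Cesa-Bianchi, 2019). Our theorems show that some such structure is necessary.

Memory lower bounds for regression have mostly concerned a single final estimate. Dagan, Kur and Shamir (2019) showed that solving certain linear systems in one pass takes quadratic memory. For nearly noiseless isotropic Gaussian data, Sharan, Sidford and Valiant (2019) proved that accuracy $\epsilon$ needs $\Omega(d\log\log(1/\epsilon))$ samples with subquadratic memory. OpenAI (2026) obtained $\Omega(d\log(1/\epsilon))$ for exact measurements. Lemma~\ref{lem:forget} is in the same spirit, since it limits the precision gained from one batch. Our application needs the exact factor $\sqrt{b/n}$ for a batch of nearly full rank. Memory--regret trade-offs are known for prediction with experts (Srinivas et al., 2022; Peng and Rubinstein, 2023), but in that setting linear memory already gives the optimal regret.

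The closest work concerns optimization with an oracle. It began with Marsden et al.\ (2022); see Menart, Nikolov and Shamir (2026) for recent results. Blanchard (2024) used a recursive construction to show that gradient descent is Pareto-optimal for the feasibility problem at accuracy $\epsilon$. The idea of multiplying a memory lower bound across nested time scales comes from that paper. Its query bounds approach $\epsilon^{-2}$ at nearly linear memory, and their exponent decreases as the memory grows. Yu and Blanchard (2026) study the high-accuracy regime of the same problem. In the feasibility problem the oracle responds to the algorithm's queries. Here the data are generated without reference to the learner, the predictions need not be linear, and the optimal exponent holds up to nearly quadratic memory.

The proofs use three further standard ideas. Lemma~\ref{lem:mono} is the argument behind Han's inequality. Charging one memory state to many conditionally independent copies is a direct-sum argument, related to the high-moment method of Raz (2017). Lemma~\ref{lem:tech}(2) is the linear Blaschke--Petkantschin formula.

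\section*{References}
{\small\setlength{\parindent}{0pt}\setlength{\parskip}{2pt}
Abe, N. and Long, P. (1999). Associative reinforcement learning using linear probabilistic concepts. \emph{ICML}.

Azoury, K. and Warmuth, M. (2001). Relative loss bounds for on-line density estimation with the exponential family of distributions. \emph{Machine Learning} 43.

Bach, F. and Moulines, E. (2013). Non-strongly-convex smooth stochastic approximation with convergence rate $O(1/n)$. \emph{NeurIPS}.

Blanchard, M. (2024). Gradient descent is Pareto-optimal in the oracle complexity and memory tradeoff for feasibility problems. \emph{FOCS}.

Cesa-Bianchi, N., Long, P. and Warmuth, M. (1996). Worst-case quadratic loss bounds for prediction using linear functions and gradient descent. \emph{IEEE Trans.\ Neural Networks} 7.

Dagan, Y., Kur, G. and Shamir, O. (2019). Space lower bounds for linear prediction in the streaming model. \emph{COLT}.

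Ding, Q., Hsieh, C.-J. and Sharpnack, J. (2021). An efficient algorithm for generalized linear bandit: online stochastic gradient descent and Thompson sampling. \emph{AISTATS}.

Foster, D. and Rakhlin, A. (2020). Beyond UCB: optimal and efficient contextual bandits with regression oracles. \emph{ICML}.

Hazan, E., Agarwal, A. and Kale, S. (2007). Logarithmic regret algorithms for online convex optimization. \emph{Machine Learning} 69.

Kuzborskij, I., Cella, L. and Cesa-Bianchi, N. (2019). Efficient linear bandits through matrix sketching. \emph{AISTATS}.

Luo, H., Agarwal, A., Cesa-Bianchi, N. and Langford, J. (2016). Efficient second order online learning by sketching. \emph{NeurIPS}.

Marsden, A., Sharan, V., Sidford, A. and Valiant, G. (2022). Efficient convex optimization requires superlinear memory. \emph{COLT}.

Menart, M., Nikolov, A. and Shamir, O. (2026). Stronger memory-query tradeoffs for convex optimization: the limitations of subquadratic memory. arXiv:2607.24827.

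Muirhead, R. (1982). \emph{Aspects of Multivariate Statistical Theory}. Wiley.

Novikoff, A. (1962). On convergence proofs on perceptrons. \emph{Symposium on the Mathematical Theory of Automata}.

OpenAI (2026). Memory and precision in noiseless Gaussian regression. Preprint, github.com/openai/math.

Peng, B. and Rubinstein, A. (2023). Near optimal memory-regret tradeoff for online learning. \emph{FOCS}.

Raz, R. (2017). A time-space lower bound for a large class of learning problems. \emph{FOCS}.

Sharan, V., Sidford, A. and Valiant, G. (2019). Memory-sample tradeoffs for linear regression with small error. \emph{STOC}.

Shen, Y., Zhang, Y. and Zhou, W.-X. (2026). SGD with dependent data: optimal estimation, regret, and inference. arXiv:2601.01371.

Srinivas, V., Woodruff, D., Xu, Z. and Zhou, S. (2022). Memory bounds for the experts problem. \emph{STOC}.

Vaidya, P. (1996). A new algorithm for minimizing convex functions over convex sets. \emph{Mathematical Programming} 73.

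Vovk, V. (2001). Competitive on-line statistics. \emph{International Statistical Review} 69.

Yu, J. and Blanchard, M. (2026). Exponential memory/query-complexity tradeoffs in high-accuracy feasibility problems. arXiv:2611.29320.
\par}

\newpage
\appendix
\begin{center}\textbf{\Large Supplementary Materials}\end{center}

\section{Proofs in Section~\ref{sec:LR}}

\subsection{Proof of Proposition~\ref{prop:upper}}

Let $\Delta_t=\beta_t-\beta^*$ and $\eta\le1$. Expanding the square in \eqref{eq:sgd} gives
\begin{equation}\label{eq:onestep}
\EE\|\Delta_{t+1}\|^2\le\EE\|\Delta_t\|^2-\eta\,\EE(X_t^\top\Delta_t)^2+\eta^2 .
\end{equation}
So $n$ rounds started from mean squared error at most $R^2\le1$, with $\eta=R/\sqrt n$, cost regret at most $2R\sqrt n$. This proves (1).

For (2), put $\lambda=1/(4\kappa d)$. Run an auxiliary SGD from zero, without projection, with a stepsize $\eta'\le1$. Its error is the sum of a noiseless part and a part that is linear in the noise and centered given the covariates. The mean square of the first part contracts by the factor $1-\eta'\lambda$ in each round. The conditional covariance of the second part stays below $\eta'I$, because
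$$\eta'(I-\eta'XX^\top)^2+\eta'^2XX^\top\preceq\eta'I\qquad\text{when }\|X\|\le1 .$$
After $n/2$ rounds, the mean squared error is therefore at most $e^{-\eta'\lambda n/2}+d\eta'$.

Use epochs of lengths $n=1,2,4,\ldots$. For the epoch of length $n$, set $\eta'=2\log T/(\lambda n)$ and $R^2=\min\{1,2d\eta'\}$. If $R=1$, start \eqref{eq:sgd} at zero. Otherwise start it at the projection of the auxiliary iterate computed during the previous epoch. The initial mean squared error is at most $R^2$, so the epoch costs at most $2R\sqrt n\le8d\sqrt{\kappa\log T}$. There are $O(\log T)$ epochs.

Finally, round all iterates to precision $(dT)^{-10}$. This changes \eqref{eq:onestep} by $O(T^{-9})$. It changes the auxiliary iterate by $O(T^{-8})$, since that update is non-expansive. Reset the auxiliary iterate to zero if its norm exceeds $T^3$, an event of probability $O(T^{-2})$ by Markov's inequality. These changes add $O(1)$ to the regret and give an $O(d\log T)$-bit algorithm. \qed

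\subsection{Proof of Lemma~\ref{lem:forget}}

All entropies in this proof are conditional on $Z$, which we omit from the notation. Put
$$a=H_b(x)-\tfrac12\log(2\pi e/b).$$
Since $\|P_Bx\|\le1$, the Gaussian maximum-entropy bound gives $a\le0$. Also $a\ge-C\ell$.

Given $(B,P_B^\perp x,Z)$, draw $x_0,x_1,\ldots,x_k$ independently from the conditional law of $x$, and independently of $s$. Each $(x_i,B,Z,s)$ has the same law as $(x,B,Z,s)$. In particular, $B$ is uniform given $(x_0,Z)$. Define
$$D=[x_1-x_0,\ldots,x_k-x_0]\in\RR^{n\times k},\qquad G=D^\top D,\qquad g=\frac1{2k}\EE\log\det G .$$
The columns of $D$ lie in $B$ and have norm at most $2$. They are independent given $(B,x_0,Z)$, so
\begin{equation}\label{eq:fiber}
\frac1k\,h(D|B,x_0)=bH_b(x)=ba+\frac b2\log\frac{2\pi e}{b}.
\end{equation}
Let $U$ be a uniform $u$-dimensional subspace independent of all these variables.

\medskip\noindent\textbf{Step 1: The copies span a large volume.} Apply Lemma~\ref{lem:tech}(3) inside $B$, with $N=b$. Together with \eqref{eq:fiber}, it gives $ba\le(b-k)g+O(k\log n)$. Hence $g$ is finite. Since $k\le b/2$ and $|a|\le C\ell$,
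\begin{equation}\label{eq:vol}
g-a\ge-O(k\ell/b).
\end{equation}

\medskip\noindent\textbf{Step 2: Forgetting $B$ turns volume into entropy.} Let $f(D|B,x_0)$ be the conditional density of $D$ on $B^k$. By Lemma~\ref{lem:tech}(2), a null set of $\RR^{n\times k}$ meets $B^k$ in a null set for almost every $B$. So $D$ has a conditional density $p(D|x_0)$ on $\RR^{n\times k}$. By the same lemma,
$$\frac{\omega_n}{\omega_b}\,p(D|x_0)\,(\det G)^{(n-b)/2}$$
is a probability density for the pair $(B,D)$, with respect to the uniform law of $B$ and Lebesgue measure on $B^k$. The true density of this pair, given $x_0$, is $f$. Non-negativity of relative entropy gives
$$h(D|x_0)\ge h(D|B,x_0)+(n-b)kg+\log(\omega_n/\omega_b).$$
By \eqref{eq:fiber} and Lemma~\ref{lem:tech}(1),
\begin{equation}\label{eq:whole}
\frac1k\,h(D|x_0)\ge ba+(n-b)g+\frac n2\log\frac{2\pi e}{n}-O(k\log n).
\end{equation}

\medskip\noindent\textbf{Step 3: Entropy of the revealed part.} We have $\EE\{D^\top P_U^\perp D\,|\,D\}=\frac{n-u}{n}G$. By concavity of $\log\det$,
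$$\EE\log\det(D^\top P_U^\perp D)\le2kg+k\log\frac{n-u}{n}.$$
Lemma~\ref{lem:tech}(3), applied inside $U^\perp$ with $N=n-u$, now gives
\begin{equation}\label{eq:seen}
\frac1k\,h(P_U^\perp D|U,x_0)\le(n-u-k)g+\frac{n-u}{2}\log\frac{2\pi e}{n}+O(k\log n).
\end{equation}
Subtract \eqref{eq:seen} from \eqref{eq:whole}. Since $0\le u-b+k\le u$, inequality \eqref{eq:vol} yields
\begin{align}
\frac1k\,h(P_UD|P_U^\perp D,U,x_0)&\ge(u+k)a+(u-b+k)(g-a)+\frac u2\log\frac{2\pi e}{n}-O(k\log n)\notag\\
&\ge u\Big\{H_b(x)+\frac12\log\frac bn-O\Big(\frac{k\ell}{b}\Big)\Big\}.\label{eq:hidden}
\end{align}

\medskip\noindent\textbf{Step 4: The copies share one message.} Conditioning on $s$ lowers an entropy by at most $M'$. Given $x_0$, the columns of $D$ are translates of $x_1,\ldots,x_k$. Subadditivity therefore gives
$$h(P_UD|P_U^\perp D,U,x_0)\le M'+\sum_{i=1}^kh(P_Ux_i|P_U^\perp x_i,U,s)=M'+ku\,H_u(x|s).$$
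Combining this with \eqref{eq:hidden} proves the lemma. \qed

\subsection{Proof of Proposition~\ref{prop:tree}}

For small $c_0$, condition \eqref{eq:treecond} forces $d$ to be large, and it gives
$$u\ge\frac{d}{8r},\qquad b\ge\frac{d}{16rL}\ge\frac{r^5\log^2d}{16c_0}.$$
Follow the path from the root to the given leaf. For its node at depth $i$, let $S^i$ be the subspace, $n_i$ the dimension, and $m_i$ the offset. Let $\sigma_i$ be the state just before the first leaf below this node is visited, and put $Z_i=(S^i,m_i,\sigma_i,\Xi)$. Given $(\beta,Z_i)$, the nested sequence drawn at this node is still uniform in $S^i$, because nothing visited earlier depends on it. Define
$$v_0=\frac1{d+2},\qquad v_{i+1}=\frac{b}{n_{i+1}}\,v_i,\qquad v=v_r .$$
The stated bounds on $v$ follow from $1/(16rL)\le b/n_i\le1/L$.

\medskip\noindent\textbf{Second moment.} Let $R_i^2=\EE\|P_{S^i}(\beta-m_i)\|^2$. Since $\beta$ has covariance $v_0I$, we have $R_0^2=n_0v_0$. Suppose the path moves from depth $i$ to child $j$, and let $B=S_j\cap S_{j-1}^\perp$. Before rounding, $P_{S_j}(\beta-m_{i+1})=P_B(\beta-m_i)$. The subspace $B$ is uniform in $S^i$, so
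$$R_{i+1}\le\sqrt{b/n_i}\,R_i+d^{-2r-2}.$$
Since $n_{i+1}v_{i+1}=(b/n_i)\,n_iv_i$, induction gives $R_r\le\sqrt{nv}+rd^{-2r-2}$. As $nv\ge d^{-r}/4$, this implies $R_r^2\le(1+\eps)nv$.

\medskip\noindent\textbf{Entropy.} We prove by induction that
\begin{equation}\label{eq:induct}
H_u(P_{S^i}\beta\,|\,Z_i)\ge\tfrac12\log(2\pi ev_i)-\eps-i\eps/r .
\end{equation}
By Stirling's formula, $h(\beta)\ge\frac d2\log(2\pi ev_0)-O(\log d)$. By the Gaussian bound, $h(P_U^\perp\beta|U,\Xi)\le\frac{d-u}2\log(2\pi ev_0)$. Hence
$$uH_u(\beta|\Xi)\ge\frac u2\log(2\pi ev_0)-I(\beta;\Xi)-O(\log d),$$
which proves the case $i=0$.

Assume \eqref{eq:induct} at depth $i$, and let $j$ and $B$ be as above. Set
$$x=P_{S_j}\beta,\qquad Z'=(Z_i,S_j),\qquad s=(\sigma_{i+1},m_{i+1}).$$
We check the hypotheses of Lemma~\ref{lem:forget} in the space $S_j$.

First, $B$ is uniform in $S_j$ given $(x,Z')$. Take a uniform basis of $S^i$ adapted to the nested sequence, and let $h_1,h_2,\ldots$ be the entropies of Lemma~\ref{lem:mono} for $(P_{S^i}\beta,Z_i)$. Then $H_b(x|Z')$ is the average of those with index in $(\dim S_{j-1},\dim S_j]$. Since $\dim S_j\le n_i-u$,
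\begin{equation}\label{eq:block}
H_b(x|Z')\ge H_u(P_{S^i}\beta\,|\,Z_i).
\end{equation}
In particular, we may take $\ell=2r\log d$.

Second, the leaves visited between $\sigma_i$ and $\sigma_{i+1}$ lie below children $1,\ldots,j-1$. Their subspaces are contained in $S_{j-1}$. Their offsets, like $m_{i+1}$, are computed from $m_i$ and from projections of $\beta$ onto subspaces of $S_{j-1}$. So $s$ can be generated from $(Z',B,P_{S_{j-1}}\beta)$ and independent randomness. Since $P_{S_{j-1}}\beta=P_B^\perp x$, this is the required conditional independence. We may take $M'=Cr(M+d\log d)$.

Choose $k=\lfloor c_1b/(r^2\log d)\rfloor$, with $c_1$ so small that $2k\le b$ and $Ck\ell/b\le\eps/(2r)$. If $c_0$ is small in terms of $c_1$, then $k\ge1$ and
$$\frac{M'}{ku}\le\frac{C}{c_1}\cdot\frac{L\,r^5(M+d\log d)\log d}{d^2}\le\frac{\eps}{2r}.$$
Lemma~\ref{lem:forget} and \eqref{eq:block} give
$$H_u(x|Z',s)\ge H_u(P_{S^i}\beta\,|\,Z_i)+\tfrac12\log(b/n_{i+1})-\eps/r .$$
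Since $Z_{i+1}$ is a function of $(Z',s)$, this proves \eqref{eq:induct} at depth $i+1$.

At the leaf, $\theta$ and $P_S\beta$ differ by a function of $Z$. Lemma~\ref{lem:mono} gives $h(\theta|Z)/n\ge H_u(P_S\beta|Z)$, which completes the proof. \qed

\subsection{Proof of Lemma~\ref{lem:sign}}

Let $W=aX^\top\theta/\sqrt v$, so that $\EE W^2=\EE\|\theta\|^2/(nv)\le1+\eps$. By Lemma~\ref{lem:mono},
$$h(W)\ge h(X^\top\theta|X,Z,O)-\tfrac12\log v\ge\frac{h(\theta|Z,O)}{n}-\tfrac12\log v\ge\tfrac12\log(2\pi e)-3\eps .$$
The relative entropy of $W$ with respect to $N(0,1)$ equals $\frac12\log(2\pi)+\frac12\EE W^2-h(W)$, which is at most $3.5\eps$. By Pinsker's inequality,
$$\PP(W\le-1/2)\ge0.308-\sqrt{1.75\eps}>1/4 .\qquad\qed$$

\subsection{Proofs of Theorem~\ref{thm:reg} and Its Corollaries}\label{sec:proofreg}

\begin{proof}[Proof of Theorem~\ref{thm:reg}]
Use the construction of Section~\ref{sec:tree} with
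$$L=\lceil\kb^{1/(2r)}\rceil,\qquad \beta^*=\rho\beta,\qquad \rho^2=\frac{\eps\kb ud}{2T}\le\frac\eps8 .$$
Condition \eqref{eq:mem} implies \eqref{eq:treecond}. We bound the regret averaged over this random instance, so we may fix the algorithm's seed.

Assign the $T$ rounds to the leaves in order, at most $\lceil T/L^r\rceil$ to each leaf. Independently, call each round \emph{isotropic} with probability $1/(2\kappa)$, and \emph{regular} otherwise. The covariate is uniform on the unit sphere of $\RR^d$ in an isotropic round. In a regular round it is uniform on the unit sphere of the current leaf's subspace. Given $\beta$ and the tree, the covariates are independent, and they satisfy Assumption~\ref{as:cov} because all subspaces have dimension at least $d/2$.

A label with mean $\mu$ has law $Q_\mu$, which is either $N(\mu,1)$ or supported on $\{-1,1\}$. In both cases,
\begin{equation}\label{eq:kl}
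\mathrm{KL}(Q_\mu\|Q_{\mu'})\le2(\mu-\mu')^2\qquad\text{for }|\mu|,|\mu'|\le1/2 .
\end{equation}
All means used below have absolute value at most $3\rho\le1/2$.

Let $\Xi$ consist of the times, covariates and labels of all isotropic rounds. Comparing with its law at $\beta=0$ and using \eqref{eq:kl},
$$I(\beta;\Xi)\le\frac{T}{2\kappa}\cdot\frac{2\rho^2}{d}\le\frac{\eps u}{2}.$$
The regular data at a leaf can be generated from $(S,P_S\beta)$. The algorithm therefore defines a traversal, and Proposition~\ref{prop:tree} applies.

Fix a round $t$, and let $O$ be the data from the earlier regular rounds of its leaf. There are fewer than $T/L^r$ of these. Compare with the law of $O$ when $\beta$ is replaced by $m$. By \eqref{eq:kl} and $L^{2r}\ge\kb$,
$$I(\theta;O|Z)\le\frac{T}{L^r}\cdot2\rho^2(1+\eps)v\le\frac{4T\rho^2}{dL^{2r}}\le2\eps u\le\eps n .$$
The state before round $t$ is a function of $(Z,O)$. Let $X$ be the covariate to be used if round $t$ is regular, and let $\widehat Y$ be the resulting prediction. Put $a=1$ if $\widehat Y\ge\rho X^\top m$, and $a=-1$ otherwise. By Lemma~\ref{lem:sign}, the event $\{aX^\top\theta\le-\sqrt v/2\}$ has probability at least $1/4$. It is independent of whether round $t$ is regular. Since $X^\top\beta^*=\rho X^\top m+\rho X^\top\theta$,
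\begin{equation}\label{eq:round}
\PP\big(|\widehat Y_t-X_t^\top\beta^*|\ge\rho\sqrt v/2\big)\ge1/8 .
\end{equation}
Finally, $L^r\le2^r\sqrt{\kb}$ and $u\ge d/(8r)$, so at every leaf
\begin{equation}\label{eq:size}
T\rho^2v\ge\frac{\eps\kb u}{4\,(16rL)^r}\ge(Cr)^{-r}d\sqrt{\kb}.
\end{equation}
By \eqref{eq:round}, round $t$ contributes at least $\rho^2v/32$ to the regret. Sum over $t$, and note that $d\sqrt{\kb}=\min\{\sqrt T,d\sqrt\kappa\}$. After averaging over the seed, some fixed choice of $\beta$ and of the tree attains the bound.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:regimes}]
In case (1), take $r=\lceil A/\delta\rceil$, so that $\kb^{1/(2r)}\le d^{\delta/2}$. In case (2), take $r=\lceil\zeta\log T/(2\log\log T)\rceil$. Then $\kb^{1/(2r)}\le(\log T)^{1/\zeta}$, and for large $T$ the left side of \eqref{eq:mem} is at most $d^2/\log T$. Also $(Cr)^r\le(\log T)^r\le T^\zeta$.
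\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:inf}]
Apply \eqref{eq:round} to a point $\widehat Y_t$ chosen from $J_t$ whenever $J_t$ is nonempty. With probability at least $1/8-1/10$, the interval covers $X_t^\top\beta^*$ and has length at least $\rho\sqrt v/2$. The claim follows from \eqref{eq:size}.
\end{proof}

\section{Proofs in Section~\ref{sec:class}}

\begin{proof}[Proof of Theorem~\ref{thm:class}]
Put $K=1/(\gamma^2d)$ and $L=\lfloor(K/256)^{1/r}/(16r)\rfloor$. If $L=0$, present the $d$ coordinate vectors with independent random labels. This sequence has margin $d^{-1/2}\ge\gamma$. It causes $d/2=\gamma^{-2}/(2K)$ mistakes in expectation, which suffices because $K<256(16r)^r$.

Otherwise, use the construction of Section~\ref{sec:tree} in dimension $d'=d-1$, with no side information. Condition \eqref{eq:treecond} holds, and $v\ge128\gamma^2$ at every leaf. Give each leaf $\tau=\lfloor\eps d'/4\rfloor$ rounds. In each round, draw $X$ uniformly from the unit sphere of $S$. If $|X^\top\theta|\ge\sqrt v/2$, present
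$$z=(X,\;X^\top m)/4,\qquad y=\operatorname{sign}(X^\top\theta).$$
Otherwise present $z=(0,\ldots,0,1)$ with $y=-1$. For $w=(\beta,-1)/\sqrt2$, an example of the first kind has $w^\top z=X^\top\theta/(4\sqrt2)$. So the whole sequence has margin $\gamma$.

Fix a round. Let $O$ consist of the earlier draws $X$ at the same leaf, together with their outcomes: positive, negative, or replaced. Then $I(\theta;O|Z)\le\tau\log3\le\eps n$. Let $a$ be the label that the algorithm would predict for $(X,X^\top m)/4$. By Lemma~\ref{lem:sign}, this example is presented and misclassified with probability at least $1/4$. The expected number of mistakes is at least
$$\frac{L^r\tau}{4}\ge\frac{K\tau}{1024\,(32r)^r}\ge(Cr)^{-r}\gamma^{-2}.$$
The sequence is generated independently of the algorithm, so some fixed sequence attains this bound.
\end{proof}

\section{Proofs in Section~\ref{sec:bandit}}

\subsection{Proof of Proposition~\ref{prop:banditupper}}

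Fix a round, drop the index $t$, and let $\alpha=T^{1/4}$. Let $e_1$ and $e_2$ be the prediction errors of the preferred arm and of the other arm. The expected squared error of the pulled arm is $V=(1-\pi)e_1^2+\pi e_2^2$. The true advantage of the preferred arm is $g+e$, where $|e|=|e_1-e_2|$. By the Cauchy--Schwarz inequality, $e^2\le2V/\pi=2V(2+\alpha g)$.

If $g+e\ge0$, the expected regret of the round is $\pi(g+e)\le1/\alpha+\sqrt V$. Otherwise it is at most
$$|e|-g\le2\sqrt V+\sqrt{2V\alpha g}-g\le2\sqrt V+\alpha V/2 .$$
In both cases it is at most $2/\alpha+2\alpha V$. Applying \eqref{eq:onestep} to the sum of the two arms' squared errors gives $\sum_t\EE V_t\le3\sqrt T$. Hence the regret is at most $8T^{3/4}$. Rounding is handled as in Proposition~\ref{prop:upper}. \qed

\subsection{Proof of Theorem~\ref{thm:bandit}}

Run the construction of Section~\ref{sec:proofreg} in dimension $d'=d-1$, with the same $\kb$. Set
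$$\beta_1^*=(\rho\beta,\,0),\qquad \beta_2^*=(0,\ldots,0,1).$$
When that construction draws $X$, present the covariate $(X,\chi)/\sqrt2$. Here $\chi=\rho X^\top m$ in a regular round, and $\chi=\pm1/\sqrt{d'}$ with an independent fair sign in an isotropic round. Given $\beta$ and the tree, these covariates are independent, symmetric and of norm at most $1$. They satisfy the sub-Gaussian bound, and the isotropic rounds contribute $I/(4\kappa d')$ to their covariance. So Assumption~\ref{as:cov} holds.

Reveal both rewards in every round. The regular data at a leaf can be generated from $(S,m,P_S\beta)$. The second arm's reward depends only on the covariate and on independent noise. The first arm's mean is $\rho X^\top\beta/\sqrt2$. The bounds on $I(\beta;\Xi)$ and $I(\theta;O|Z)$ from Section~\ref{sec:proofreg} therefore still hold.

In a regular round, the first arm's mean exceeds the second's by $\rho X^\top\theta/\sqrt2$. Apply Lemma~\ref{lem:sign} with $a=1$ if the algorithm would pull the first arm, and $a=-1$ otherwise. As in \eqref{eq:round}, each round has regret at least $\rho\sqrt{v/8}$ with probability at least $1/8$. By \eqref{eq:size},
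$$\Reg(T)\ge c\,\big\{T\cdot(Cr)^{-r}d\sqrt{\kb}\big\}^{1/2}.$$
Since $\kb^{1/4}\sqrt{dT}=\min\{T^{3/4},\kappa^{1/4}\sqrt{dT}\}$, the theorem follows by averaging.

For Remark~\ref{rem:arm}, consider an isotropic round and the event $E=\{|\rho X^\top\beta|\le1/(2\sqrt{d'})\}$. By Chebyshev's inequality, $\PP(E^c)\le4\rho^2\le\eps$. On $E$, the sign of $\chi$ determines the better arm, and the gap is at least $1/\sqrt{8d'}$. Every linear form of the covariate has kurtosis at most $3$, so removing $E^c$ removes at most a fraction $\sqrt{3\eps}$ of its second moment. By symmetry, each arm receives half of the remainder. \qed

\section{Technical Lemmas}

For $N\ge k$, define
$$\omega_N=\frac{\pi^{Nk/2-k(k-1)/4}}{\prod_{i=0}^{k-1}\Gamma((N-i)/2)}.$$
Write a full-rank matrix $D\in\RR^{N\times k}$ as $D=QG^{1/2}$, where $G=D^\top D$ and $Q$ has orthonormal columns. In these coordinates, Lebesgue measure is
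\begin{equation}\label{eq:polar}
{\rm d}D=\omega_N\,(\det G)^{(N-k-1)/2}\,{\rm d}G\,{\rm d}Q,
\end{equation}
where ${\rm d}Q$ is the uniform probability measure (Muirhead, 1982, Theorems 2.1.14 and 2.1.15).

\begin{lemma}\label{lem:tech}
Let $1\le k\le N\le n$ and $n\ge2$.
\begin{enumerate}
\item[(1)] $\log\omega_N=\frac{Nk}{2}\log\frac{2\pi e}{N}+O(k^2\log n)$.
\item[(2)] If $B$ is a uniform $N$-dimensional subspace of $\RR^n$ and $\varphi\ge0$ is measurable, then
$$\int_{\RR^{n\times k}}\varphi(D)\,{\rm d}D=\frac{\omega_n}{\omega_N}\,\EE\int_{B^k}\varphi(D)\,(\det G)^{(n-N)/2}\,{\rm d}D .$$
\item[(3)] If a random matrix $D\in\RR^{N\times k}$ has columns of norm at most $2$ and $N>k$, then for any side information $Z$,
$$h(D|Z)\le\frac{N-k}{2}\,\EE\log\det G+\frac{Nk}{2}\log\frac{2\pi e}{N}+O(k^2\log n).$$
\end{enumerate}
\end{lemma}

\begin{proof}
By Stirling's formula, $\log\Gamma((N-i)/2)=\frac N2\log\frac N{2e}+O(k\log n)$ for $0\le i<k$. This proves (1).

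For (2), apply \eqref{eq:polar} in $\RR^n$ and in $B$. A uniform orthonormal $k$-frame in a uniform subspace is uniform in $\RR^n$, so the two sides agree.

For (3), use \eqref{eq:polar} with $N$ rows and with $k$ rows. It shows that
$$q(D)=\frac{\omega_k}{\omega_N}\,(\det G)^{-(N-k)/2}\,(2\pi)^{-k^2/2}\,e^{-\operatorname{tr}(G)/2}$$
is a probability density on $\RR^{N\times k}$. Hence $h(D|Z)\le-\EE\log q(D)$. The claim follows from (1) and $\operatorname{tr}G\le4k$.
\end{proof}

\end{document}
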